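\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Y}{\mathrm{Y}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hy}{\hat y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Loc}{Loc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{YANGIAN MODULES AND LOCAL SYSTEMS ON SURFACES}
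\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-dimensional representations of the Yangian
$\Y(\gl_N)$ which commute with a fixed family of real modules. We
prove that they provide a monoidal categorification of the
Fock--Goncharov upper cluster algebra of $SL_n$-local systems, for
every $n$ and every unpunctured marked surface of any genus. The
simple objects form a basis which has nonnegative structure constants
and is invariant under the mapping class group. We deduce a monoidal
categorification of the $SL_n$-character variety of every surface
with nonempty boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$, and all modules are finite-dimensional. Consider a
cluster algebra, or an upper cluster algebra, $U$. An abelian monoidal
category $\cM$ of finite length with a biexact tensor product is a
{\em monoidal categorification\/} of $U$ if there is a ring isomorphism
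\[
K_0(\cM)\simeq U
\]
under which every cluster monomial is the class of a simple object.
The simple objects then form a basis of $U$ whose structure constants
are Jordan--H\"older multiplicities. The notion is due to Hernandez
and Leclerc \cite{HL1}; we use it in the form adopted in \cite{KKKO2}.

Its origin is the representation theory of Yangians and quantum affine
algebras. Futorny, Molev and Ovsienko \cite{FMO} introduced
Harish-Chandra modules over $\Y(\gl_N)$, a class which contains all
finite-dimensional modules. Their results concern $N=2$, where the
finite-dimensional irreducible modules are tensor products of
evaluation modules \cite{Ta,CP}, and they point to the lack of such a
description in higher rank. The characters of irreducible modules can
be computed by Kazhdan--Lusztig theory, but their tensor products are
still poorly understood. For instance, the modules admitting no tensor
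factorization are classified only for $N=2$; see \cite{CMY,HKLP}.

In this paper we show that these tensor products contain the
multiplication of functions on the moduli spaces of $SL_n$-local
systems, for all surfaces with boundary and all $n$. This also solves
a categorification problem on the geometric side. Fock and Goncharov
\cite{FG} attached an upper cluster algebra $U_n(S)$ to a marked
surface $S$. The theta functions of \cite{GHKK} give it a positive
basis; see \cite{GS}. Categorifications are much scarcer. They are
available for polygons \cite{KKKO2,Q3} and, up to the choice of
coefficients, for the annulus with two marked points \cite{CW}.
Thurston \cite{Th} raised the question for the skein algebra of an
arbitrary surface, which is the case $n=2$. Skein algebras of genus
zero are realized as Grothendieck rings in \cite{AKS}. To our
knowledge, no monoidal categorification in the above sense was known in
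arbitrary genus, even for $n=2$.

Our results are as follows. Let $S$ be a marked surface without
punctures and let $n\geq2$. We construct a monoidal category of
$\Y(\gl_N)$-modules, where $N=nk+3$ and $k$ depends only on $S$. After
finitely many simple modules are inverted, and some of these are
identified with the unit object, it becomes a monoidal categorification
of $U_n(S)$ (Theorem~\ref{thm:main}). The structure constants of the
resulting basis $\cB_n(S)$ are multiplicities in tensor products of
irreducible Yangian modules (Corollary~\ref{cor:mult}). The basis is
independent of all choices and is invariant under the mapping class
group (Theorem~\ref{thm:canon}). Finally, a subset of it is a basis of
the ring of functions on the $SL_n$-character variety. That ring is
thus also the Grothendieck ring of an abelian monoidal category
(Theorem~\ref{thm:char}).

The central step is combinatorial (Theorem~\ref{thm:embed}). The
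cluster structure on Yangian modules is given by a piece of the
triangular lattice. We remove the vertices of a sublattice and show
that what remains is mutation equivalent to the $SL_n$-quiver of a
surface whose genus grows with $N$. Every marked surface can be cut out
of one of these. The surface in question is the conjugate surface
\cite{GK} of a piece of the honeycomb graph, or the spectral cover of a
triangle \cite{GMN}. The idea of putting local systems of higher rank
on it appears in the work of Goncharov and Kontsevich \cite{GKo}.
Universality questions for subquivers are studied in \cite{FIL}. On
the algebraic side we use the method of real modules of Kang,
Kashiwara, Kim and Oh \cite{KKKO1,KKKO2}, and the triangular bases and
the freezing technique of Qin \cite{Q1,Q3}.

We do not treat groups other than $SL_n$, closed surfaces, or cluster
structures with punctures. The mapping class group is shown to act on
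the basis, not on the category. For $n=2$ we do not compare our basis
with the band basis of \cite{Th}.

\section{Preliminaries}

\subsection{Cluster algebras}

We identify a quiver with a skew-symmetric matrix $(b_{ij})$. Arrows
between frozen vertices may have weight $1/2$. Let $t$ be a seed with
variables $x_i$, $i\in I$. For a mutable vertex $j$ set
\[
\beta_j=(b_{ij})_{i\in I}\in\Z^I,\qquad \hy_j=x^{\beta_j}.
\]
The seed has {\em full rank\/} if the $\beta_j$ are linearly
independent. The {\em upper cluster algebra\/} $U(t)$ is the
intersection of the rings of Laurent polynomials over $\Z$ in all
clusters. In particular, frozen variables are inverted. We write
$U^+(t)\supseteq U(t)$ for the intersection taken only over $t$ and its
immediate neighbours. If $J$ is a set of mutable vertices, then $t_J$
denotes the seed $t$ with all vertices outside $J$ frozen.

Mutation at a vertex of a full subquiver commutes with restriction to
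that subquiver. If a quiver is a sum $Q'+Q''$ and no arrow of $Q''$ is
incident to $j$, then its mutation at $j$ is $\mu_j(Q')+Q''$.

For $m\geq0$ let $\Lambda_m$ be the quiver with vertices
$(a,b,c)\in\N^3$, $a+b+c=m$, and arrows
\[
v\to v+\epsilon,\qquad \epsilon\in\{(1,-1,0),\ (0,1,-1),\ (-1,0,1)\}.
\]
A cyclic permutation of the coordinates preserves the arrows, and a
transposition reverses them.

\subsection{Yangians}

The Yangian $\Y(\sll_N)$ is the Hopf quotient of $\Y(\gl_N)$ in which
the quantum determinant equals $1$. By a module we mean a
$\Y(\sll_N)$-module. We write $X(z)$ for the twist of $X$ by the shift
automorphism; the action on $X(z)$ is polynomial in $z$. A simple
module $M$ is {\em real\/} if $M\ot M$ is simple. The following
resummation of Drinfeld's universal $R$-matrix is constructed in
\cite{GTLW}.

\begin{prop}\label{prop:R}
For all modules $X$ and $M$ there is a homomorphism
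$c_{X,M}(z):X(z)\ot M\to M\ot X(z)$ which is meromorphic in $z\in\C$
and invertible for generic $z$. It is natural in $X$, and
\begin{equation}\label{eq:cable}
c_{X\ot X',M}(z)=(c_{X,M}(z)\ot1)(1\ot c_{X',M}(z)).
\end{equation}
\end{prop}

\begin{thm}\label{thm:ambient}
There is a monoidal Serre subcategory $\cC_N$ of the category of
$\Y(\sll_N)$-modules whose Grothendieck ring $K$ has the following
properties.
\begin{enumerate}
\item $K$ is a polynomial ring over $\Z$. It is a cluster algebra of
full rank with $N-1$ frozen variables, which are not inverted. The
mutable part of one of its quivers is $\Lambda_{N-3}$.
\item Every cluster monomial is the class of a simple module.
\item $K$ has a grading $\wt$ by the root lattice of $\sll_N$. The
classes of simple modules are homogeneous, and their weights span the
lattice.
\end{enumerate}
\end{thm}

Indeed, $K$ is the ring of functions on the upper unitriangular
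subgroup of $SL_N$, and the simple modules give its dual canonical
basis. This is proved in \cite{HL2} for the quantum loop algebra. It
carries over to the Yangian by the equivalence of \cite{GTL}, which
respects $q$-characters and hence products in the Grothendieck ring.
For the cluster structure see \cite{BFZ,GLS1}, and for (2) see
\cite{KKKO2,Q1}. We shall also use that cluster variables are
irreducible elements of $K$; see \cite[Theorem~1.3]{GLS2}.

\subsection{Marked surfaces}\label{subsec:surf}

A {\em marked surface\/} $S$ is a compact connected oriented surface
with nonempty boundary and a finite set of marked points. We require
all marked points to lie on the boundary, with at least one on each
component. Discs with fewer than three marked points are excluded.

Fix $n\geq2$. Let $T_n$ be the quiver obtained from $\Lambda_n$ by
deleting the three corners and giving weight $1/2$ to the arrows along
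the sides. For a triangulation $\tau$ of $S$, place a copy of $T_n$ in
each triangle, in accordance with the orientation. Identify the
vertices on common edges and add up the arrows. The result is the
quiver $Q_n(\tau)$ of \cite{FG}. Its vertex set is $V=J\sqcup B$, where
$B$ consists of the vertices on $\partial S$; these are frozen.

Any two triangulations are related by flips \cite{Ha}, and a flip is a
sequence of mutations at vertices inside the quadrilateral
\cite[Section~10]{FG}. The upper cluster algebra of $Q_n(\tau)$ is
therefore independent of $\tau$. We denote it by $U_n(S)$.

Let $\cA_S$ be the moduli space of twisted $SL_n$-local systems on $S$
with a decorated flag at each marked point. We recall three facts from
\cite[Sections~9, 10]{FG}.
\begin{enumerate}
\item The $x_i$, $i\in V$, are birational coordinates on $\cA_S$. A
variable in a triangle depends only on the decorated flags at its
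corners, parallel transported to that triangle.
\item The $\hy_j$, $j\in J$, are the pull-backs of birational
coordinates on the moduli space of $PGL_n$-local systems with a flag at
each marked point.
\item Given generic flags at three corners of a quadrilateral which
span a triangle of $\tau$, the $\hy_j$ on the diagonal and inside the
other triangle are birational coordinates for the fourth flag.
\end{enumerate}
Since $\pi_1(S)$ is free and there are no punctures, every point of the
moduli space in (2) lifts to $\cA_S$. Hence the $\hy_j$ are
algebraically independent, so $Q_n(\tau)$ has full rank.

Let $\cA_S^\times\subseteq\cA_S$ be the open part where the two flags
at the ends of each boundary edge are in general position. If $S$ has
at least two marked points, then by \cite{IOS}
\begin{equation}\label{eq:IOS}
\C\ot U_n(S)=\cO(\cA_S^\times),
\end{equation}
and this ring is generated by the cluster variables and the inverses of
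the frozen ones.

\section{Surfaces in the triangular lattice}

In this section we find every quiver $Q_n(\tau)$ inside a seed of $K$.
The first lemma expresses the cluster nature of the outer automorphism
of $SL_n$, which is known; see \cite{GS}. We include a proof because we
need the arrows between frozen vertices.

\begin{lem}\label{lem:star}
Some sequence of mutations at interior vertices transforms $T_n$ into a
quiver isomorphic to $T_n$, by an isomorphism which preserves each side
and reverses the order of its vertices.
\end{lem}

\begin{proof}
Take the wiring diagram of a reduced word of the longest element of the
symmetric group on $n$ letters. Number the strands $1,\dots,n$ from top
to bottom at the left end. We define a quiver whose vertices are the
chambers of levels $1,\dots,n-1$ and additional vertices
$z_1,\dots,z_{n-1}$. Consider a crossing with left chamber $\ell$ and
right chamber $\ell'$. It contributes
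\begin{itemize}
\item an arrow $\ell\to\ell'$;
\item half-arrows $\ell'\to w\to\ell$ for each vertex $w$ which is the
chamber directly above or directly below the crossing;
\item arrows $\ell'\to z_j\to\ell$ if the two strands are $j$ and
$j+1$.
\end{itemize}
We also join $z_j$ and $z_{j+1}$ by a half-arrow, directed from the
vertex whose crossing comes first in the word.

For the word
$(s_{n-1}\cdots s_1)(s_{n-1}\cdots s_2)\cdots(s_{n-1})$, the crossings
of consecutively numbered strands are exactly those of level $n-1$. Its
quiver is $T_n$. The three sides are formed by the leftmost chambers,
the rightmost chambers and the $z_j$. Turning the diagram upside down
gives another reduced word. Its quiver is isomorphic to $T_n$, with
levels $i$ and $n-i$ exchanged and $z_j$ exchanged with $z_{n-j}$. So it
suffices to show that any two reduced words give quivers related by
mutations at bounded chambers.

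A commutation move does not change the quiver. Consider a move
$s_is_{i+1}s_i\to s_{i+1}s_is_{i+1}$ on strands $p<q<r$. Before the
move, let $u_0,u,u_1$ be the chambers of level $i$ and $v_0,v_1$ those
of level $i+1$, from left to right. The move replaces $u$ by a chamber
$v$ between $v_0$ and $v_1$. Ignore the $z_j$ for the moment. The arrows
at $u$ are
\[
u_0\to u,\qquad v_1\to u,\qquad u\to u_1,\qquad u\to v_0 .
\]
The three crossings also contribute the arrow $v_0\to v_1$, the
half-arrows $v_0\to u_0$ and $u_1\to v_1$, and half-arrows to the
levels $i-1$ and $i+2$. Mutation at $u$ reverses the four displayed
arrows, creates $u_0\to u_1$, removes $v_0\to v_1$ and reverses the two
named half-arrows. With $u$ renamed $v$, this is the contribution of
the three new crossings.

If $q=p+1$, the mutation turns $u\to z_p\to u_0$ into
$v_1\to z_p\to v$. If $r=q+1$, it turns $u_1\to z_q\to u$ into
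$v\to z_q\to v_0$. If both hold, it also adds an arrow $z_q\to z_p$,
which reverses the half-arrow $z_p\to z_q$. All of this agrees with the
rule, since the move reverses the order of the three crossings. The
strands $p$ and $r$ are never consecutive.
\end{proof}

\begin{prop}\label{prop:lattice}
For each $k\geq1$ there is a marked surface $L_k$ with a triangulation
$\tau_k$, both independent of $n$, with the following property. The
full subquiver of $\Lambda_{nk}$ on the vertices outside $n\Z^3$ is
transformed into $Q_n(\tau_k)$, up to arrows between boundary vertices,
by mutations at non-boundary vertices. The genus of $L_k$ tends to
infinity with $k$.
\end{prop}

\begin{proof}
The lines on which some coordinate is divisible by $n$ cut
$\Lambda_{nk}$ into $k^2$ triangles. The points of an upward triangle
have the form $np+(a,b,c)$, and those of a downward triangle the form
$np-(a,b,c)$. Here $p\in\Z^3$ is fixed and $(a,b,c)$ runs over
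$\Lambda_n$. The deleted vertices are the corners of these triangles.
In the coordinates $(a,b,c)$, an upward triangle carries $T_n$ and a
downward triangle carries $T_n^{\rm op}$. An arrow on a common side
receives weight $1/2$ from each of them.

Adjacent triangles meet along sides with the same equation. On a side
$c=0$, the point $(a,b,0)$ of one triangle is the point $(b,a,0)$ of
the other, and similarly for the other sides. Apply
Lemma~\ref{lem:star} inside every downward triangle. Afterwards it
carries $T_n^{\rm op}$ again, but now points with {\em equal\/}
coordinates are identified.

Let $L_k$ be the surface obtained by gluing the triangles according to
this new rule. Orient the upward triangles by the order of the
coordinates and the downward ones oppositely. These orientations are
compatible, and the quiver obtained is that of the resulting
triangulation $\tau_k$.

We check that there are no punctures. The triangles around a vertex of
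$\tau_k$ with coordinates $(n,0,0)$ are reached from one another by
crossing sides $b=0$ and $c=0$. They form a row of the original planar
subdivision, and this row ends on the boundary. The same holds for the
other two kinds of vertices.

Finally, $L_k$ retracts onto a connected graph with $k^2$ vertices and
$3k(k-1)/2$ edges. Its Euler characteristic is $(3k-k^2)/2$. It has
$3k$ boundary edges, hence at most $3k$ boundary components. So its
genus tends to infinity.
\end{proof}

\begin{example}
For $n=2$, the six vertices around a deleted point form a hexagon with
alternating arrows. This is the quiver of an annulus with three marked
points on each boundary component.
\end{example}

\begin{lem}\label{lem:cut}
Let $S$ be a marked surface. For all large $k$ there are pairwise
distinct, non-crossing arcs in $L_k$, one for each boundary edge of
$S$, which cut off a copy of $S$.
\end{lem}

\begin{proof}
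Let $m$ be the number of marked points of $S$. Glue $S$ along its whole
boundary to a sphere with holes, whose remaining boundary components
are marked in the same way as those of $L_k$. The genus of the
resulting marked surface $L$ does not depend on $k$.

Join the marked points of $S$ to one marked point of $L$ by paths
outside $S$ which are disjoint except at their common end. Drag the
marked points of $S$ along these paths. The boundary edges of $S$
become $m$ non-crossing curves in $L$. They cut off a copy of $S$ and
at most $m$ other regions.

For large $k$ we can add handles to the other regions, at least one to
each, so that the total genus is that of $L_k$. The new marked surface
is homeomorphic to $L_k$. No region is a monogon or a bigon. Therefore
the curves are noncontractible, pairwise non-isotopic and not isotopic
to boundary edges.
\end{proof}

\begin{thm}\label{thm:embed}
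Let $S$ be a marked surface with a triangulation $\tau$. There is an
integer $k$, depending only on $S$, with the following property. For
every $n\geq2$ and $N=nk+3$, the cluster algebra $K=K_0(\cC_N)$ has a
seed $t$ whose mutable vertices include the vertex set $V=J\sqcup B$ of
$Q_n(\tau)$, and whose entries $b_{ij}$ with $i\in V$, $j\in J$ are
those of $Q_n(\tau)$.
\end{thm}

\begin{proof}
Choose $k$ as in Lemma~\ref{lem:cut}, and extend $\tau$ to a
triangulation $\tau'$ of $L_k$. Start with the seed whose mutable part
is $\Lambda_{nk}$. Apply the mutations of
Proposition~\ref{prop:lattice}, and then those which realize a sequence
of flips from $\tau_k$ to $\tau'$.
\end{proof}

\section{Modules commuting with real modules}\label{sec:freeze}

Here we attach a monoidal category to a seed of $K$ in which some
vertices have been frozen.

\subsection{Orders of poles}

For nonzero modules $X$ and $M$, let $\nu_M(X)$ and $\nu'_M(X)$ be the
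orders of the pole at $z=0$ of $c_{X,M}(z)$ and of its inverse. These
integers may be negative. The leading Laurent coefficients are nonzero
homomorphisms
\[
r_{X,M}:X\ot M\to M\ot X,\qquad r'_{X,M}:M\ot X\to X\ot M .
\]
Set $d_M(X)=\nu_M(X)+\nu'_M(X)$. Then $d_M(X)\geq0$. If $d_M(X)=0$, the
two leading coefficients are mutually inverse. Otherwise both of their
compositions vanish.

By Proposition~\ref{prop:R}, the functions $\nu_M$ and $\nu'_M$ are
subadditive on tensor products and do not increase on passing to
subquotients. Hence the condition $d_M=0$ is preserved by tensor
products and nonzero subquotients. On modules which satisfy it, $\nu_M$
is additive on tensor products and unchanged on subquotients.

The next lemma adapts arguments of \cite{KKKO1,KKKO2} to the Yangian.

\begin{lem}\label{lem:real}
Let $M$ be real and let $Z$ be simple.
\begin{enumerate}
\item $Z\ot M$ is simple if and only if $d_M(Z)=0$.
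\item If $d_M(Z)>0$, then every composition factor $Z'$ of $Z\ot M$
satisfies $d_M(Z')<d_M(Z)$. Moreover, $\nu_M$ is not constant on these
factors.
\end{enumerate}
\end{lem}

\begin{proof}
Put $X=Z\ot M$, $r=r_{Z,M}$ and $r'=r'_{Z,M}$. If $X$ is simple, then
$r$ is invertible and $d_M(Z)=0$. In particular, $d_M(M)=0$ and
$r_{M,M}$ is a nonzero scalar. By \eqref{eq:cable}, the maps $r_{X,M}$
and $r'_{X,M}$ are nonzero multiples of $r\ot1$ and $r'\ot1$, and
$d_M(X)=d_M(Z)$.

We use the following observation. Suppose that $W'\subseteq M\ot Z$ is
a nonzero submodule and that $W'\ot M\subseteq M\ot W$ for a subspace
$W\subseteq X$. Then $W=X$. Indeed, contracting the first tensor factor
of $W'$ with all linear forms gives the image of a nonzero homomorphism
$M^*\ot W'\to Z$, which is all of $Z$.

For a submodule $W\subseteq X$, naturality gives
$r(W)\ot M\subseteq M\ot W$. So every proper submodule of $X$ lies in
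$X_0=\Ker r$. This proves (1).

Now let $d_M(Z)>0$. Then $0\neq X_0\neq X$. Since $r\ot1$ vanishes on
$X_0\ot M$, we have $\nu_M(X_0)<\nu_M(X)$. Since $rr'=0$, the image of
$r'\ot1$ lies in $X_0\ot M$, and so $\nu'_M(X/X_0)<\nu'_M(X)$. This
gives the inequality in (2).

By the observation, $r(X)\ot M$ is not contained in $M\ot X_0$. Hence
the simple module $X/X_0$ satisfies $\nu_M(X/X_0)=\nu_M(X)$, which
exceeds the value of $\nu_M$ on any composition factor of $X_0$.
\end{proof}

\subsection{The category of a frozen seed}

Let $t$ be any seed of $K$, with index set $I$, and let $M_i$ be the
simple module of class $x_i$. These modules are real. For $a\in\N^I$ we
write $M^a$ for the simple module of class $x^a$. We abbreviate
$d_{M_i}$ and $\nu_{M_i}$ to $d_i$ and $\nu_i$.

Choose a set $J$ of mutable vertices and put $F=I\setminus J$. Let
$\cS$ be the set of simple modules $Z$ in $\cC_N$ such that $Z\ot M_i$
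is simple for all $i\in F$. Define
\[
\deg Z=\big(\wt Z,\ (\nu_i(Z))_{i\in F}\big),\qquad Z\in\cS.
\]
This is an element of a lattice which we denote by $\Gamma$. For
$\gamma\in\Gamma$, let $\cM_\gamma$ consist of $0$ and of the modules
$X$ in $\cC_N$ such that $d_i(X)=0$ for all $i\in F$ and all
composition factors of $X$ have degree $\gamma$. Set
\[
\cM=\bigoplus_{\gamma\in\Gamma}\cM_\gamma .
\]
By the preceding subsection, $\cM$ is a full subcategory of $\cC_N$
closed under direct sums and subquotients, and
$\cM_\gamma\ot\cM_{\gamma'}\subseteq\cM_{\gamma+\gamma'}$. Its set of
simple objects is $\cS$.

\begin{prop}\label{prop:K0}
The set $\cS$ contains the modules of all cluster monomials of $t_J$,
and it is stable under tensoring with $M_i$ for $i\in F$. Moreover,
\[
K_0(\cM)[x_i^{-1}:i\in F]=U(t_J)=U^+(t_J).
\]
\end{prop}

\begin{proof}
The product of a cluster monomial of $t_J$ and a variable $x_i$,
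$i\in F$, is a cluster monomial. This proves the first claim, and the
second follows because $\cM$ is monoidal.

Let $Z$ be a simple module in $\cC_N$ and let $i\in F$. On passing to a
composition factor of $Z\ot M_i$, the value of $d_i$ drops unless it is
already zero, by Lemma~\ref{lem:real}. The values of the other $d_l$,
$l\in F$, do not increase. So $[Z]x^a\in K_0(\cM)$ for large
$a\in\N^F$. The left side of the formula therefore equals
$K[x_i^{-1}:i\in F]$. It lies in $U(t_J)$ by the Laurent phenomenon.

Conversely, let $f\in U^+(t_J)$. Write $f$ as a reduced fraction over
the factorial ring $K$. Its denominator is a monomial in the
irreducible elements $x_i$, $i\in I$. For $j\in J$, it is also a
monomial in the variables of $\mu_j(t)$, none of which is associated to
$x_j$. Hence it involves only the $x_i$ with $i\in F$.
\end{proof}

Define a linear map $\deg:\Q^I\to\Q\ot\Gamma$ by
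$\deg a=\sum_ia_i\deg M_i$.

\begin{lem}\label{lem:deg}
For $Z\in\cS$, all exponents in the Laurent expansion of $[Z]$ with
respect to $t$ have degree $\deg Z$. The kernel of $\deg$ is spanned by
the $\beta_j$, $j\in J$.
\end{lem}

\begin{proof}
For large $a\in\N^I$, the element $[Z]x^a$ is a polynomial in the
$x_i$. Its monomials are the classes of the composition factors of
$Z\ot M^a$, and these all have degree $\deg Z+\deg a$. This proves the
first claim.

Let $l$ be any mutable vertex of $t$, and let $M'_l$ be the module of
the mutated variable. The module $M'_l\ot M_l$ has two composition
factors $M^a$ and $M^{a'}$, with $a-a'=\beta_l$. They have equal
weights. For $i\neq l$ we have $d_i(M'_l\ot M_l)=0$, so they have equal
$\nu_i$. By Lemma~\ref{lem:real}, they have different $\nu_l$. Thus
\[
\wt\beta_l=0,\qquad \nu_i(\beta_l)=0\quad(i\neq l),\qquad
\nu_l(\beta_l)\neq0 .
\]
By Theorem~\ref{thm:ambient}, the $\beta_l$ are linearly independent
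and there are $|I|-(N-1)$ of them. So they span the kernel of $\wt$.
The second claim follows.
\end{proof}

\section{Category of a marked surface}\label{sec:main}

Fix $S$, $\tau$ and $n$. We apply Section~\ref{sec:freeze} to the seed
$t$ and the set $J$ of Theorem~\ref{thm:embed}. Then $F=B\sqcup E$,
where $E=I\setminus V$. It remains to remove the variables $x_e$,
$e\in E$.

The vectors $\beta_j$, $j\in J$, stay linearly independent after
restriction to $V$, because $Q_n(\tau)$ has full rank. Their span thus
meets $\Q^E$ in zero. By Lemma~\ref{lem:deg},
\begin{equation}\label{eq:indep}
\text{the degrees $\deg M_e$, $e\in E$, are linearly independent.}
\end{equation}

\begin{lem}\label{lem:spec}
The substitution $x_e\mapsto1$, $e\in E$, induces an isomorphism
\[
U(t_J)/(x_e-1:e\in E)\simeq U_n(S),
\]
which takes cluster variables to the corresponding cluster variables.
\end{lem}

\begin{proof}
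Let $s$ be the seed of $Q_n(\tau)$. The substitution takes the exchange
relations of $t_J$ and of its mutations to those of $s$ and of its
mutations. So it maps $U(t_J)$ into $U(s)\subseteq U^+(s)$. By
Proposition~\ref{prop:K0}, it suffices to prove the isomorphism with
$U^+$ in place of $U$ on both sides.

Let $H\subseteq\Z^I$ be generated by the $\beta_j$, $j\in J$, and let
$\bar H$ be its projection to $\Z^V$. A Laurent polynomial lies in
$U^+$ if and only if, for all $j\in J$ and $m>0$, its coefficient of
$x_j^{-m}$ is divisible by $(1+\hy_j)^m$. Hence $U^+(t_J)$ is graded by
$\Z^I/H$, and $U^+(s)$ is graded by $\Z^V/\bar H$.

The projection maps each coset of $H$ bijectively onto a coset of
$\bar H$. This bijection preserves the exponent of $x_j$ and commutes
with the addition of $\beta_j$. So each homogeneous component of
$U^+(t_J)$ maps isomorphically onto a component of $U^+(s)$. The
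components with a given image are permuted simply transitively by the
Laurent monomials in the $x_e$. The lemma follows.
\end{proof}

For $i\in F$ and homogeneous $X$ in $\cM$, put $\sigma_i(X)=r_{X,M_i}$.
These isomorphisms are natural in $X$, and they are multiplicative by
\eqref{eq:cable}. In other words, they define a half-braiding on $M_i$.
The endomorphisms
\begin{equation}\label{eq:scalars}
\sigma_i(M_i),\qquad \sigma_i(M_l)\,\sigma_l(M_i)\qquad(i,l\in F)
\end{equation}
of simple modules are nonzero scalars. We may multiply $\sigma_i(X)$ by
$\chi_i(\deg X)$ for any character $\chi_i:\Gamma\to\C^\times$. By
\eqref{eq:indep}, we can choose the characters so that the scalars
\eqref{eq:scalars} equal $1$ for $i,l\in E$.

We now use two standard constructions. Since \eqref{eq:scalars} are
nonzero scalars, the $M_i$ can be inverted \cite[Section~2]{KKOP}. This
gives an abelian monoidal category $\widetilde\cM$ with a biexact
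tensor product and an exact monoidal functor $\cM\to\widetilde\cM$. Its
objects are $X\ot M^a$, with $X$ in $\cM$ and $a\in\Z^F$, and
\[
\Hom_{\widetilde\cM}(X\ot M^a,X'\ot M^{a'})
=\varinjlim_{b\in\N^F}\Hom_{\cM}(X\ot M^{a+b},X'\ot M^{a'+b}).
\]
The grading and the half-braidings extend to $\widetilde\cM$. Since the
scalars equal $1$ on $E$, the $M_e$ can then be identified with the
unit object \cite[Appendix~A]{KKK}. This gives a monoidal category
$\cM_n(S)$ with the same objects as $\widetilde\cM$ and with
\begin{equation}\label{eq:orbit}
\Hom_{\cM_n(S)}(X,X')
=\bigoplus_{a\in\Z^E}\Hom_{\widetilde\cM}(X,X'\ot M^a).
\end{equation}

\begin{thm}\label{thm:main}
For every marked surface $S$ and every $n\geq2$, the category
$\cM_n(S)$ is a monoidal categorification of $U_n(S)$.
\end{thm}

\begin{proof}
The modules $Z\ot M^b$, with $Z\in\cS$ and $b\in\N^F$, are simple. It
follows from the formula for morphisms that the objects $Z\ot M^a$,
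$a\in\Z^F$, are simple in $\widetilde\cM$. It also follows that two of
them are isomorphic exactly when the elements $[Z]x^a$ coincide. Every
object has a finite filtration with such factors. Hence
$K_0(\widetilde\cM)=U(t_J)$ by Proposition~\ref{prop:K0}.

By \eqref{eq:indep}, at most one summand in \eqref{eq:orbit} is nonzero
when $X$ and $X'$ are homogeneous. So $\cM_n(S)$ is equivalent, as an
additive category, to the direct sum of the $\widetilde\cM_\gamma$ over
a set of representatives of $\Gamma/\deg\Z^E$. It is therefore abelian
of finite length, and its tensor product is biexact. Its simple objects
are the $\Z^E$-orbits of simple objects of $\widetilde\cM$. Thus
\[
K_0(\cM_n(S))=U(t_J)/(x_e-1:e\in E),
\]
which is $U_n(S)$ by Lemma~\ref{lem:spec}. The cluster monomials are
classes of simple objects by Proposition~\ref{prop:K0}.
\end{proof}

Let $\cB_n(S)$ be the basis of $U_n(S)$ formed by the simple objects.
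For $Z\in\cS$ let $b(Z)$ be the corresponding basis element. Every
element of $\cB_n(S)$ is the product of some $b(Z)$ and a Laurent
monomial in the boundary variables.

\begin{cor}\label{cor:mult}
Let $Z,Z'\in\cS$. Non-isomorphic composition factors $Z''$ of the
$\Y(\gl_N)$-module $Z\ot Z'$ give distinct elements $b(Z'')$. The
multiplicity of $Z''$ equals the coefficient of $b(Z'')$ in
$b(Z)\,b(Z')$.
\end{cor}

\begin{proof}
All composition factors have the same degree. By \eqref{eq:indep},
distinct ones lie in distinct $\Z^E$-orbits.
\end{proof}

\section{The basis is canonical}

In this section we show that $\cB_n(S)$ does not depend on the way $S$
was placed in the lattice. The argument is that of Qin's uniqueness
theorem for triangular bases \cite{Q1}.

The ring $K$ is the specialization at $q=1$ of a quantum cluster
algebra. The classes of simple modules lift to its dual canonical
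basis, which has structure constants in $\N[q^{\pm1/2}]$ and contains
the quantum cluster monomials \cite{KKKO2}. The quantum torus of a seed
has a basis $X^g$, $g\in\Z^I$, with
\[
X^gX^h=q^{\lambda(g,h)/2}X^{g+h},\qquad
\lambda(g,\beta_l)=\delta\,g_l .
\]
Here $\delta$ is a nonzero constant which does not depend on the seed
or on $N$. For a vector $v$ indexed by the mutable vertices, put
$\beta v=\sum v_l\beta_l$. The next result is contained in
\cite{KKKO2,KK,Q1,Q2}.

\begin{thm}\label{thm:tri}
For every seed of $K$, the dual canonical basis has the following
properties.
\begin{enumerate}
\item Each basis element has an expansion
$\sum_{0\leq v\leq w}c_vX^{g+\beta v}$, where $c_0=c_w=1$ and every
$c_v$ is invariant under $q^{1/2}\mapsto q^{-1/2}$. The element is
determined by its leading exponent $g$, and also by its trailing
exponent $g+\beta w$. We denote it by $b_g$.
\item For $a\in\N^I$,
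\[
q^{-\lambda(a,g)/2}X^ab_g\in b_{a+g}
+\sum_{v>0}\mathfrak m\,b_{a+g+\beta v},
\]
where $\mathfrak m=q^{\varepsilon/2}\Z[q^{\varepsilon/2}]$ and the sign
$\varepsilon$ depends only on conventions.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:canon}
For each triangulation $\tau$ of $S$ we have
\[
\cB_n(S)=\{\,x^g\,\Phi_{g|_J}(\hy)\ :\ g\in\Z^V\},
\]
where the polynomials $\Phi_h$, $h\in\Z^J$, depend only on the mutable
part of $Q_n(\tau)$. Consequently, $\cB_n(S)$ is independent of all
choices and is invariant under the mapping class group of $S$.
\end{thm}

\begin{proof}
Consider the dual canonical elements which lift $\cS$. By positivity of
the structure constants, their span is a subalgebra. For the same
reason, multiplication by $X_i$, $i\in F$, takes each of them to
another one, up to a power of $q^{1/2}$. We adjoin their normalized
products with Laurent monomials in these $X_i$, and keep the notation
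$b_g$ for the enlarged family. By Lemma~\ref{lem:deg}, the vector $w$
of such an element is supported on $J$.

The quiver $\Lambda_{N-3}$ has a green-to-red sequence \cite{GLS1}.
This property passes to mutations and to full subquivers \cite{Mu}. Fix
such a sequence for the mutable part of $Q_n(\tau)$. It produces a
cluster $(Y_j)_{j\in J}$ of $t_J$ in which the leading exponent of
$Y_j$ restricts on $J$ to the negative of the $j$-th basis vector.

For $g\in\Z^I$ write $g|_J=g^+-g^-$, with $g^\pm\in\N^J$ of disjoint
supports. Let $P_g$ be the product of $X^{g^+}$, the quantum cluster
monomial $Y^{g^-}$, and a Laurent monomial in the $X_i$, $i\in F$. We
choose the last factor and the normalization so that the leading term
is $X^g$.

The $X_i$ with $i\in F$ commute with the $X^{\beta_j}$ for $j\in J$. So
Theorem~\ref{thm:tri}(2) shows that $b_g$ exists for every $g$, and
that $P_g-b_g$ is an $\mathfrak m$-linear combination of the
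$b_{g+\beta v}$ with $0\neq v\in\N^J$. Inverting this relation in
formal series, we get
\[
b_g=P_g+\sum_{0\neq v\in\N^J}m_vP_{g+\beta v},\qquad m_v\in\mathfrak m.
\]
The coefficient of $X^{g+\beta v}$ on the right must be invariant under
$q^{1/2}\mapsto q^{-1/2}$. This determines the $m_v$ recursively.

The coefficient of $X^{g+\beta v}$ in $P_g$ depends only on $v$, on
$g|_J$ and on the matrix $(b_{ij})_{i,j\in J}$. Indeed, quantum
$F$-polynomials do not depend on the frozen variables \cite{Tr}, and
$\lambda(g,\beta_l)=\delta g_l$. By the recursion, the same is true for
the coefficients of $b_g$. Setting $q=1$ and $x_e=1$ gives the formula.

Mutations in $J$ do not change the modules $M_i$, $i\in F$. So they do
not change the basis, and the formula holds for every triangulation of
$S$. A mapping class takes $\tau$ to a triangulation with an isomorphic
quiver, and hence preserves the basis.
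\end{proof}

\section{Category of a character variety}

Let $\Sigma$ be a compact connected oriented surface with nonempty
boundary, other than a disc. Let $\Loc_n(\Sigma)$ be the moduli stack
of twisted $SL_n$-local systems on $\Sigma$. A spin structure
identifies its ring of functions with that of the character variety,
\[
\cO(\Loc_n(\Sigma))\simeq\C[\Hom(\pi_1\Sigma,SL_n)]^{SL_n}.
\]
For $n=2$ this is the classical specialization of the Kauffman bracket
skein algebra of $\Sigma$.

Put one red and one blue marked point on each boundary component, and
call the resulting marked surface $S$. The map
$\cA_S^\times\to\Loc_n(\Sigma)$ is smooth with irreducible fibres. It
is surjective, since each blue flag can be chosen in general position
to its two neighbours. By \eqref{eq:IOS}, $\cO(\Loc_n(\Sigma))$ is
therefore the subring of $\C\ot U_n(S)$ consisting of the functions
which do not depend on the decorated flags.

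\begin{lem}\label{lem:blue}
The functions in $\C\ot U_n(S)$ which do not depend on the blue
decorated flags are spanned by a subset of $\cB_n(S)$. The same holds
for the red ones.
\end{lem}

\begin{proof}
At each blue point, cut off the triangle containing its two boundary
edges. Let $S_0$ be the remaining marked surface. Choose a
triangulation of $S$ containing these triangles. Let $V_0$ be the set
of vertices in $S_0$ and $J_0$ the set of those interior to $S_0$. By
fact (1) of Section~\ref{subsec:surf}, applied to $S$ and to $S_0$, a
function $f\in\C\ot U_n(S)$ is independent of the blue decorated flags
if and only if all its exponents lie in $\Z^{V_0}$.

We have $\beta_j\in\Z^{V_0}$ for $j\in J_0$. By fact (3), the $\hy_j$
with $j\in J\setminus J_0$ are coordinates for the blue flags once a
generic point of $\cA_{S_0}$ is fixed. So the corresponding $\beta_j$
are linearly independent modulo $\Q^{V_0}$. Complete them to a basis of
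$\Q^V/\Q^{V_0}$ and take the dual basis. We obtain linear forms on
$\Q^V$ which are nonnegative on all $\beta_j$ and have common kernel
$\Q^{V_0}$. Let $\phi$ be one of these forms.

Suppose that all exponents of $f\neq0$ lie in $\Z^{V_0}$, and expand
$f$ in the basis $\cB_n(S)$. By Theorem~\ref{thm:tri}(1), the elements
of this basis have distinct leading exponents and distinct trailing
exponents. This remains true after setting $x_e=1$, because the family
$b_g$ is stable under multiplication by $x_e^{\pm1}$.

Among the basis elements which occur in $f$, consider those whose
leading exponent has the smallest value of $\phi$. Choose one whose
leading exponent $g$ is minimal for the order in which
$g\leq g+\beta v$ for $v\in\N^J$. The monomial $x^g$ occurs in no other
basis element of the expansion. Hence it occurs in $f$, and
$\phi(g)=0$. Thus $\phi\geq0$ on all exponents of all the basis
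elements which occur. The same argument with trailing exponents gives
$\phi\leq0$. As this holds for each $\phi$, all those exponents lie in
$\Z^{V_0}$.
\end{proof}

\begin{thm}\label{thm:char}
The ring $\cO(\Loc_n(\Sigma))$ is spanned by a subset of $\cB_n(S)$.
This basis has nonnegative integer structure constants and is invariant
under the mapping class group of $\Sigma$. The objects of $\cM_n(S)$
whose composition factors belong to it form a monoidal Serre
subcategory $\cM_n(\Sigma)$, and
\[
\C\ot K_0(\cM_n(\Sigma))\simeq\cO(\Loc_n(\Sigma)).
\]
\end{thm}

\begin{proof}
The ring is the intersection of the two subspaces of
Lemma~\ref{lem:blue}, so it is spanned by a subset of $\cB_n(S)$. Since
it is a subring, the product of two elements of this subset involves
only elements of the subset. Hence the subcategory is monoidal, and the
isomorphism and the positivity follow from Theorem~\ref{thm:main}. The
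mapping class group preserves the subring, and it preserves $\cB_n(S)$
by Theorem~\ref{thm:canon}.
\end{proof}

\end{document}
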